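\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Positive entropy forces KAM tori in some degenerate nearly integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
KAM theory protects invariant tori when the unperturbed system is nondegenerate. The geodesic flow of the round sphere is completely degenerate, and small perturbations of it can have positive metric entropy. We show that on $S^2$ the chaotic motion can never fill the phase space. Every Finsler metric $C^r$ close to the round one has a positive measure set of KAM tori, unless all of its geodesics are closed or at most two of them are. No twist condition, arithmetic condition or genericity is assumed. In particular, no Riemannian metric near the round one has an ergodic geodesic flow. Similarly, no area-preserving map of the disc or the sphere near a rotation is mixing, or is ergodic with positive entropy.
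\end{abstract}

\maketitle

\section{Introduction}

The theorem of Kolmogorov, Arnol'd and Moser \cite{Ko,Ar,M} sets a limit to the disorder that a small perturbation can create in an integrable Hamiltonian system. If the frequencies of the system really vary from torus to torus, then most invariant tori survive, and chaos is confined to the gaps between them. When the frequencies do not vary, the theorem is silent. The extreme case is a flow all of whose orbits are closed, such as the geodesic flow of the round sphere. There the tori can indeed disappear: Katok \cite{K1} found non-reversible Finsler metrics on $S^2$, arbitrarily $C^\infty$ close to the round one, whose geodesic flows are ergodic. These flows have two closed orbits and zero entropy. This leads to the question of the present paper: can a small perturbation of a degenerate integrable system be chaotic on its whole phase space?

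Without the smallness requirement this is possible. Katok \cite{K2} constructed Bernoulli diffeomorphisms of the disc, and Donnay \cite{D} and Burns and Gerber \cite{BG} constructed ergodic geodesic flows with positive entropy on $S^2$. Knieper and Weiss \cite{KW} asked whether a positively curved metric on $S^2$ can be ergodic or have positive metric entropy.

Small perturbations with positive metric entropy are more recent. Burago and Ivanov \cite{BI} obtained them for the round $S^n$, $n\ge4$, in the class of Finsler metrics. Chen \cite{Ch} did the same for the flat torus $\mathbb T^3$, where KAM theory applies. Berger and Turaev \cite{BT} proved Herman's conjecture that they exist near the identity map of the disc. Burago, Chen and Ivanov \cite{BCI} then treated all integrable Hamiltonians, and Riemannian examples near the round $S^2$ appear in \cite{PL}. In each case the entropy is produced on a small invariant set. For the degenerate systems, nothing seemed to prevent a better construction from spreading it everywhere. We prove that on $S^2$ there is an obstruction.

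\begin{main}
There exist $r\in\mathbb N$ and $\epsilon>0$ such that the geodesic flow of every smooth Finsler metric on $S^2$ that is $\epsilon$-close to the round metric in the $C^r$ sense has at least one of the following properties.
\begin{enumerate}
\item[(a)] A set of positive Liouville measure is filled with invariant $2$-tori carrying minimal flows, and the geodesic flow is neither ergodic nor topologically transitive.
\item[(b)] All geodesics are closed.
\item[(c)] There are at most two closed geodesics, and the topological entropy is zero.
\end{enumerate}
If the metric is reversible, for instance Riemannian, then \textup{(a)} or \textup{(b)} holds.
\end{main}

Thus positive entropy, metric or topological, forces the existence of KAM tori. Near the round metric, the ergodic half of the question of Knieper and Weiss has a negative answer. Case (b) occurs for Zoll metrics and case (c) for Katok's metrics, so neither can be dropped. The same proof gives a statement about maps.

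\begin{theorem}\label{maps}
Let $\Sigma$ be the round $2$-sphere or the closed Euclidean disc. There exist $r\in\mathbb N$ and $\epsilon>0$ such that every smooth area-preserving diffeomorphism $f$ of $\Sigma$ that is $\epsilon$-close in $C^r$ to a rotation, possibly the identity, has at least one of the following properties.
\begin{enumerate}
\item[(a)] $f$ has KAM circles \textup{(Definition \ref{kam})}.
\item[(b)] $f$ has finite order.
\item[(c)] $f$ has exactly two periodic points on the sphere, or exactly one on the disc. It has zero topological entropy, and $f^{q_n}\to\id$ uniformly for some $q_n\to\infty$.
\end{enumerate}
In particular, $f$ is not mixing, and it is not both ergodic and of positive entropy.
\end{theorem}

The closest earlier results obtain invariant circles without twist from an arithmetic condition. Herman's last geometric theorem \cite{FK1} needs a Diophantine rotation number at a fixed point or on the boundary. R\"ussmann's theorem \cite{R} needs analyticity and the Brjuno condition. Case (c) is the realm of the Anosov--Katok construction \cite{AK}. Rigidity of such pseudo-rotations was studied in \cite{AFLXZ}, and Avila and Krikorian have announced that pseudo-rotations near a rotation are limits of conjugates of rotations (see \cite{FK2}). Those works assume that there are no further periodic points. Here this is a consequence of the absence of KAM circles.

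To prove the theorems we first approximate a map near the identity, very accurately, by an autonomous Hamiltonian flow. This is classical averaging \cite{N}. The main step is a dichotomy for this flow, with polynomial bounds: either it twists on an annulus that is not too thin, or it is almost exactly periodic on the whole disc. In the first case Moser's theorem applies. In the second, an iterate of the map is much closer to the identity than the map itself, and we start again. Passing to such iterates with polynomial control is an idea also found in \cite{AFLXZ} and in the work of Avila and Krikorian. The induction resembles Eliasson's almost reducibility scheme \cite{E}.

\section{Preliminaries}

All maps and metrics are $C^\infty$; only their size is measured in finite norms. Closeness of Finsler metrics is measured on the unit tangent bundle of the round metric.

\begin{definition}\label{kam}
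An area-preserving map $f$ \textit{has KAM circles} if, for some $m\ge1$, a set of positive area is a union of disjoint simple closed $C^1$ curves such that
\begin{itemize}
\item the curves bound a nested family of $f^m$-invariant discs;
\item on each curve, $f^m$ is conjugate to a Diophantine rotation.
\end{itemize}
\end{definition}

There are uncountably many such curves, so two of them bound an $f^m$-invariant annulus of arbitrarily small area. Hence $f$ has nonempty invariant open sets whose closures have arbitrarily small area. In particular $f$ is neither ergodic nor topologically transitive.

We shall work with one model surface, which is suited to sections of flows. Let $D\subset\mathbb R^2$ be the closed unit disc and put
$$b(x)=1-|x|^2,\qquad \omega=b\,dx_1\wedge dx_2 .$$
Let $\mathcal D$ be the group of diffeomorphisms of $D$ that preserve $\omega$. Put $J(v_1,v_2)=(v_2,-v_1)$. For a smooth function $u$ on $D$, the Hamiltonian vector field of $H=b^2u$ is
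\begin{equation}\label{Xu}
X_u=b^{-1}J\nabla H=b\,J\nabla u+2u\,J\nabla b .
\end{equation}
It is smooth and tangent to $\partial D$, and its flow lies in $\mathcal D$.

We write $\|\cdot\|_k$ for the $C^k$ norm on $D$. Parameters $N,A,P,r$ will be fixed later, in this order, and after them a large number $\Lambda$. The letter $C$ denotes an absolute constant, which may grow from one occurrence to the next. It does \textit{not} depend on these parameters or on the order of a derivative. The symbols $\lesssim$ and $O(\cdot)$ allow a factor that depends on $N,A,P,r$, but not on $\Lambda$ or on the maps considered.

We use the following standard inequalities \cite[Appendix A]{H}. For $0\le j\le k$,
\begin{align}
\|v\|_j&\lesssim\|v\|_0^{1-j/k}\|v\|_k^{j/k},\label{interp}\\
\|v\circ g\|_k&\lesssim\|v\|_k\|g\|_1^k+\|v\|_1\|g\|_k+\|v\|_0 .\label{comp}
\end{align}
There are also linear smoothing operators $S_\lambda$, $\lambda\ge1$, on functions on $D$, with
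\begin{equation}\label{smooth}
\|S_\lambda v\|_k\lesssim\lambda^{k-j}\|v\|_j,\qquad \|v-S_\lambda v\|_j\lesssim\lambda^{j-k}\|v\|_k .
\end{equation}

Finally, let $e_1,\dots,e_m$ be maps of $D$ with $\sum\|e_j-\id\|_1\le1$. Then, uniformly in $m$,
\begin{equation}\label{prod}
\|e_m\circ\dots\circ e_1-\id\|_k\lesssim\sum_j\|e_j-\id\|_k .
\end{equation}
Indeed, the partial compositions $E_j$ are uniformly bounded in $C^1$, and $E_j-E_{j-1}=(e_j-\id)\circ E_{j-1}$. So \eqref{prod} follows from \eqref{comp} and Gronwall's inequality. In the same way, the time $\pm1$ maps of a vector field $X$ with $\|X\|_1\le1$ differ from the identity by $O(\|X\|_k)$ in $C^k$.

\section{Approximation by a Hamiltonian flow}

\begin{lemma}\label{proj}
There is a linear operator $\Pi$ from vector fields on $D$ to functions such that $\Pi X_u=u$ and $\|\Pi V\|_k\lesssim\|V\|_{k+2}$. If $V=e-\id$ with $e\in\mathcal D$ and $\|V\|_2\le1$, then
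$$\|V-X_{\Pi V}\|_0\lesssim\|V\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $\beta=\iota_V\omega$, $\sigma=\dv(bV)$ and $H_0(x)=\int_0^1\beta_{tx}(x)\,dt$. By Poincar\'e's homotopy formula,
$$\beta-dH_0=\Big(\int_0^1\sigma(tx)\,t\,dt\Big)(x_1dx_2-x_2dx_1).$$
The form $\beta$ vanishes at every point of $\partial D$. Hence the radial derivative of $H_0$ vanishes there, and $H_0|_{\partial D}=c+\kappa(\theta)$, where $c$ is the mean value and $\|\kappa\|_2\lesssim\|\sigma\|_1$.

Fix a radial cutoff $\chi$, equal to $1$ near $\partial D$ and to $0$ near the origin. The function $H=H_0-c-\chi\kappa$ and its differential vanish on $\partial D$. We set $\Pi V=H/b^2$. Division by $b$ costs one derivative, and the first two assertions follow.

The form $dH-\beta$ vanishes on $\partial D$ and is $O(\|\sigma\|_1)$ in $C^1$. Dividing it by $b$ gives $\|V-X_{\Pi V}\|_0\lesssim\|\sigma\|_1$. If $e\in\mathcal D$, then $b(x+V)\det(I+DV)=b(x)$. The linear part of this identity is $\sigma$, so $\|\sigma\|_1\lesssim\|V\|_2^2$.
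\end{proof}

\begin{definition}
Let $\mathcal S(\Lambda)$ be the set of $g\in\mathcal D$ with
$$\|g-\id\|_0\le\Lambda^{-N},\qquad\|g-\id\|_r\le\Lambda^r .$$
A vector field $X=X_u$ is \textit{$L$-normalized} if $\max|X|=1$ and $\|X\|_k\le L^k$ for $1\le k\le r$. Its flow is denoted by $\phi^t$.
\end{definition}

\begin{lemma}\label{aver}
Let $N\ge16$, $P\ge N$, $r\ge20P$, and let $\Lambda$ be large. Suppose that $g\in\mathcal S(\Lambda)$ and $\delta:=\|g-\id\|_0\ge\Lambda^{-P}$. Then $g=\phi^\tau\circ e$, where $\phi^t$ is the flow of a $\Lambda^9$-normalized vector field, $\delta/2\le\tau\le2\delta$, and
$$\|e-\id\|_k\lesssim\delta\Lambda^{2k-P}\qquad(0\le k\le r).$$
\end{lemma}

\begin{proof}
Put $\lambda=\Lambda^2$ and let $\Phi_u$ be the time-one map of $X_u$. Starting with $u_0=0$, define
$$V_j=\Phi_{u_j}^{-1}\circ g-\id,\qquad \hat u_j=S_\lambda\Pi V_j,\qquad u_{j+1}=u_j+\hat u_j .$$
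We prove by induction, for $0\le j\le P$, that
\begin{equation}\label{ind}
\|V_j\|_0\le\delta_j:=\delta\Lambda^{-j},\qquad\|V_j\|_r\le\Lambda^{r+7j}.
\end{equation}
This holds for $j=0$. Assume it up to some $j<P$. Since $\delta_j\ge\Lambda^{-2P}$, inequality \eqref{interp} gives $\|V_j\|_k\lesssim\delta_j\lambda^k$ for $k\le r$. By \eqref{smooth} and Lemma \ref{proj},
\begin{equation}\label{sizes}
\|X_{\hat u_j}\|_k\lesssim\delta_j\lambda^{k+3},\qquad\|X_{u_{j+1}}\|_k\lesssim\delta\lambda^{k+3},\qquad\|X_{u_{j+1}}\|_r\lesssim\Lambda^{r+7j+6}.
\end{equation}
In particular $\|X_{u_{j+1}}\|_1\le1$. So \eqref{comp} gives the second inequality of \eqref{ind} for $j+1$.

Comparing the two differential equations, and using $g=\Phi_{u_j}\circ(\id+V_j)$, we obtain in $C^0$
$$\Phi_{u_{j+1}}=\Phi_{u_j}+X_{\hat u_j}+O(\delta\delta_j\lambda^7),\qquad g=\Phi_{u_j}+V_j+O(\delta\delta_j\lambda^4).$$
Moreover, by Lemma \ref{proj} and \eqref{smooth},
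$$\|V_j-X_{\hat u_j}\|_0\lesssim\|V_j\|_2^2+\lambda^{3-r}\|V_j\|_r\lesssim\delta_j^2\lambda^4+\Lambda^{7j+6-r}.$$
All these errors are $O(\delta_j\Lambda^{-2})$. Hence $\|V_{j+1}\|_0\lesssim\delta_j\Lambda^{-2}$, which completes the induction.

Now let $e=\id+V_P$, $\tau=\max|X_{u_P}|$ and $X=X_{u_P}/\tau$. We have $g-\id=X_{u_P}+O(\delta^2\lambda^7+\delta\Lambda^{-P})$ in $C^0$, so $\delta/2\le\tau\le2\delta$. The remaining assertions follow from \eqref{interp}, \eqref{ind} and \eqref{sizes}.
\end{proof}

\section{Flows without twist}

In this section $L$ is large, $r\ge10$, and $X=X_u$ is $L$-normalized, with Hamiltonian $H=b^2u$. Note that $|\nabla H|=b|X|$, and that $\|u\|_k\lesssim L^{k+2}$ for $k\le r-2$. Every closed orbit has period $\gtrsim1/L$, because its velocity has mean zero and logarithmic derivative $O(L)$.

A closed orbit is \textit{$\gamma$-regular} if $|\nabla H|\ge\gamma$ along it. Such an orbit belongs to a family of closed orbits $O_h\subset\{H=h\}$, with smooth period $T(h)$. We call $T'(h)$ its \textit{twist}.

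\begin{lemma}\label{deriv}
Let $K\ge L$. Suppose that, along the orbit of $x$, the functions $|X|$ and $b$ are positive and vary by a factor of at most $K$. Then $\|D^k\phi^t(x)\|\lesssim K^{Ck}$ for $|t|\le K$ and $1\le k\le r$.
\end{lemma}

\begin{proof}
In the orthonormal frame $X/|X|$, $JX/|X|$, the matrix $D\phi^t$ is triangular. Its first diagonal entry is a ratio of values of $|X|$, and its determinant is a ratio of values of $b$. Variation of constants then bounds the remaining entry. So $\|D\phi^t\|\lesssim K_1:=K^C$ at all points of the orbit, for $|t|\le K$.

For $k\ge2$, variation of constants expresses $D^k\phi^t$ as the integral over $s$ of $D\phi^{t-s}$ applied to a sum of terms $D^iX(D^{k_1}\phi^s,\dots,D^{k_i}\phi^s)$, with $i\ge2$ and $\sum k_j=k$. By induction, $\|D^k\phi^t\|\lesssim K_1^{5k-4}$.
\end{proof}

\begin{proposition}\label{notwist}
There is an absolute constant $C$ with the following property. Let $\gamma\le L^{-C}$, and suppose that $|T'|\le\gamma$ on every $\gamma$-regular orbit. Then:
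\begin{enumerate}
\item[(i)] $X$ has a zero $z$ with $b(z)\ge L^{-C}$, $|\det DX(z)|\ge L^{-C}$, and $|X(x)|\ge L^{-C}|x-z|$ for all $x\in D$;
\item[(ii)] there is $T\in[L^{-2},L^C]$ such that $\|\phi^T-\id\|_0\le L^C\gamma$, and $\|\phi^t\|_k\lesssim L^{Ck}$ for $|t|\le T$ and $1\le k\le r$.
\end{enumerate}
\end{proposition}

\begin{proof}
The thresholds named below all have the form $L^{\pm C}$. Each is chosen in terms of the previous ones, and none depends on $\gamma$.

\smallskip
\textit{Step 1. An annulus of closed orbits.}
Near a point where $|X|=1$ there is a point where $|X|\ge1/2$ and $b\gtrsim1/L$. Since $\|H\|_2\lesssim L$, the interval $H(D)$ has length at least $L^{-C}$.

We use the simplest case of Yomdin's quantitative Sard theorem \cite{Y}. Cut $D$ by a square grid of mesh $s$. On each cell, let $p$ be a quadratic Taylor polynomial of $H$. Then $|H-p|\lesssim L^2s^3$ and $|\nabla H-\nabla p|\lesssim L^2s^2$. The points of the cell where $|\nabla H|\le s^2$ lie in a convex set on which $|\nabla p|\lesssim L^2s^2$. So their $H$-values lie in an interval of length $O(L^2s^3)$. Summing over the cells, the set of all such values has measure $O(L^2s)$.

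Take $s=L^{-C}$ so that this set covers less than half of $H(D)$. The level sets of the remaining values are unions of $s^2$-regular closed orbits. The integral over $h$ of their total period is at most $\int_D\omega$. Hence there is an $L^{-C}$-regular orbit $O_{h_0}$ with period $T:=T(h_0)\le L^C$.

Continue this orbit in both directions until the minimum of $|\nabla H|$ on it first equals $\gamma$. We get orbits $O_h$, $h_-\le h\le h_+$, which fill a closed annulus $U$ in the interior of $D$. By hypothesis,
\begin{equation}\label{isoch}
|T(h)-T|\lesssim\gamma\qquad(h_-\le h\le h_+).
\end{equation}
In particular all these periods are at most some $T_1=L^C$.

\smallskip
\textit{Step 2. Slow points of $U$ lie near nondegenerate zeros.}
By \eqref{Xu}, $X\cdot\nabla b=bw$ with $\|w\|_1\le L^C$. Since $X$ preserves $\omega$, we have $\tr DX=-w$. Differentiating $X\cdot\nabla b=bw$ gives
$$DX^{\top}\nabla b=w\nabla b+O\big(L^C(b+|X|)\big).$$
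So where $b\le1/2$, the matrix $DX$ is triangular up to this error in the tangential--normal frame, with diagonal entries $-2w$ and $w$. In particular
\begin{equation}\label{det}
\det DX=-2w^2+O\big(L^C(b+|X|)\big).
\end{equation}

Let $x\in U$, and suppose $v:=|X(x)|\le v_0$, where $v_0=L^{-C}$ is small enough for the rest of this step. Put $M=DX(x)$ and $\mu=(LT_1)^{-1}$. Use \eqref{det} if $b(x)\le\sqrt v$, and $|w|\le2v/b$ otherwise. In both cases $(\tr M)^2\le|\det M|+L^C\sqrt v$.

We claim that $|\det M|\ge\mu^2$. If not, both eigenvalues of $M$ are $O(\mu)$, so $\|e^{tM}\|\lesssim LT_1$ for $0\le t\le T_1$. Let $T_x$ be the period of $x$. The matrix $B=\int_0^{T_x}e^{tM}dt$ has eigenvalues of modulus at least $T_x/2$, and therefore $\|B^{-1}\|\le L^C$. The displacement $y(t)=\phi^t(x)-x$ satisfies
$$\dot y=X(x)+My+O(L^2|y|^2).$$
By variation of constants and a continuity argument, $|y(t)|\le L^Cv$ for $t\le T_1$, and $y(T_x)=BX(x)+O(L^Cv^2)$. This is nonzero, which contradicts periodicity and proves the claim.

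It follows that $|X(x')-X(x'')|\ge L^{-C}|x'-x''|$ on the part of $D$ within distance $L^{-C}$ of $x$. Choose a threshold $\beta_0=L^{-C}$, and then decrease $v_0$ if necessary.
\begin{itemize}
\item If $b(x)\ge\beta_0$, the inverse function theorem gives an interior zero of $X$ near $x$.
\item If $b(x)<\beta_0$ and $\beta_0$ is small enough, then $|w(x)|\gtrsim\mu$ by \eqref{det}. Near $x$, the tangential component of $X|_{\partial D}$ then has derivative of modulus $\gtrsim\mu$, and it is $O(v+L\beta_0)$ at the boundary point nearest to $x$. So $X$ has a zero on $\partial D$ near $x$.
\end{itemize}
In both cases $x$ is within $L^Cv$ of the set
$$Z=\big\{z:\ X(z)=0,\ \ |\det DX(z)|\ge\mu^2/2,\ \ \text{and } z\in\partial D\text{ or }b(z)\ge\beta_0/2\big\}.$$

\smallskip
\textit{Step 3. Boxes.}
Distinct points of $Z$ are at least $L^{-C}$ apart. Near each $z\in Z$ there are coordinates $(\xi,\eta)$, centered at $z$, of one of two types:
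\begin{align*}
\text{center:}&\quad H-H(z)=\pm(\xi^2+\eta^2),&&\omega=\rho\,d\xi\wedge d\eta;\\
\text{saddle:}&\quad H-H(z)=\xi\eta^n,&&\omega=\rho\,\eta^{n-1}d\xi\wedge d\eta .
\end{align*}
For an interior zero this is the Morse lemma, and $n=1$ in the saddle case. For a boundary zero we take $(\xi,\eta)=(u,b)$ and $n=2$. This is possible because, by \eqref{Xu} and \eqref{det}, $u(z)=0$ and the tangential derivative of $u$ has modulus $\gtrsim\mu$.

The charts have size at least $L^{-C}$. They and their inverses have $C^2$ norm at most $L^C$. For interior zeros this is seen by rescaling until $H$ is $C^5$ close to a normalized quadratic form. Also $L^{-C}\le|\rho|\le L^C$ and $|\nabla\rho|\le L^C$.

The \textit{box} of a center is $\{\xi^2+\eta^2\le a^2\}$, which is an invariant disc. The box of a saddle is $\{|\xi|,|\eta|\le a\}\cap D$. We choose $a=L^{-C}$ so that the boxes of size $2a$ are pairwise disjoint, the interior boxes are at distance at least $L^{-C}$ from $\partial D$, and $a\sup|\nabla\rho|\le\frac12\inf|\rho|$. By Step 2 there is $v_1=L^{-C}$ such that $|X|\ge v_1$ at all points of $U$ outside the boxes.

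In a saddle box, $\dot\xi=n\xi/\rho$ and $\dot\eta=-\eta/\rho$. Up to reflections, an orbit with $|H-H(z)|=s$ crosses the box in time
$$t(s)=\int_{(s/a)^{1/n}}^a|\rho|(s\eta^{-n},\eta)\,\frac{d\eta}{\eta}.$$
When we differentiate, the lower limit contributes $-|\rho|/(ns)$, and the integrand contributes at most $a\sup|\nabla\rho|/(ns)$ in modulus. Hence
\begin{equation}\label{pass}
L^{-C}s^{-1}\le-t'(s)\le L^Cs^{-1}.
\end{equation}

We also need to control orbits near $\partial D$. On the level $\{H=h\}$ we have
\begin{equation}\label{collar}
|h|=b^2|u|\le L^Cb^2,\qquad |X|\le4|u|+L^Cb .
\end{equation}
Thus for each threshold $v=L^{-C}$ there is $\beta(v)=L^{-C}$ such that $|u|\ge v/8$ wherever $b\le\beta(v)$ and $|X|\ge v$. We take $\beta(v)$ so small that this collar misses the interior boxes. If an orbit has a point with $b=\beta(v)$ and $|X|\ge v$, then $|h|\ge L^{-C}$, and so $b\ge L^{-C}$ along the whole orbit.

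\smallskip
\textit{Step 4. The orbits of $U$ keep away from the saddles.}
Suppose that $O_h\subset U$ meets a saddle box. Let $\sigma$ be the minimum of $|h-H(z)|$ over the saddles $z$ whose boxes it meets. We claim that $\sigma\ge L^{-C}$. By symmetry assume $h>h_0$. By continuity we may ignore the finitely many $h$ for which $O_h$ passes through a corner of a box.

The orbit consists of passages through saddle boxes and of outer arcs. There are at most $L^C$ of each, since an outer arc takes time at least $L^{-C}$. We first note that
\begin{equation}\label{blow}
b\ge L^{-C}\sigma^{1/2}\quad\text{on }O_h .
\end{equation}
If $O_h$ meets a boundary box, then $\sigma\le|h|$, and \eqref{collar} applies. Otherwise $O_h$ meets an interior box. It then either avoids the collar $\{b\le\beta(v_1)\}$, or crosses $\{b=\beta(v_1)\}$ with speed at least $v_1$. In both cases $b\ge L^{-C}$.

Let $W=\nabla H/|\nabla H|^2$. The flow of $W$ maps levels to levels, and on each level the time form is $\pm\iota_W\omega$. So the $h$-derivative of the duration of an outer arc is $\int\dv_\omega W\,dt$ plus two end terms. The end terms are $O(L^C|W|)$, since the sides of the boxes are crossed with normal speed at least $L^{-C}$. On outer arcs,
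$$|W|=\frac1{b|X|},\qquad|\dv_\omega W|=\frac1b\,\Big|\dv\frac{JX}{|X|^2}\Big|\le\frac{L^C}b .$$
By \eqref{blow}, the outer arcs contribute at most $L^C\sigma^{-1/2}$ to $|T'(h)|$.

By \eqref{pass}, a passage contributes positively to $T'(h)$ if $H(z)>h$, and negatively if $H(z)<h$. Consider a negative passage, and follow its arc continuously as the level decreases from $h$. It stays in $U$ as long as the level exceeds both $h_0$ and $H(z)$. Since $z\notin U$, we must have $H(z)<h_0$, and $O_{h_0}$ crosses the same box. As $O_{h_0}$ is $L^{-C}$-regular, we get
$$h-H(z)\ge h_0-H(z)\ge L^{-C}.$$
So the negative passages contribute at most $L^C$ in total. If $\sigma$ is smaller than this last lower bound, then it is attained at a positive passage, and
$$T'(h)\ge L^{-C}\sigma^{-1}-L^C\sigma^{-1/2}-L^C .$$
Since $|T'(h)|\le\gamma\le1$, the claim follows.

Consequently there is $v_2=L^{-C}$ such that every orbit in $U$ either lies in the box of a center or has $|X|\ge v_2$ everywhere.

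\smallskip
\textit{Step 5. The annulus $U$ is almost the whole disc.}
Call an orbit \textit{balanced} if $|X|$ and $b$ vary along it by a factor of at most $L^C$. The nonconstant orbits in the box of a center are balanced. So is any interior orbit on which $|X|\ge v_2/2$. Indeed, if it stays in the collar $\{b\le\beta(v_2/2)\}$, then $b^2=|h/u|$ with $v_2/16\le|u|\le L^C$. Otherwise $b\ge L^{-C}$ on it, by Step 3.

Each of the orbits $O_{h_\pm}$ has a point where $b|X|=\gamma$. So it has one of two forms.
\begin{itemize}
\item It lies in the box of a center. Then it bounds a disc of diameter at most $L^C\gamma$ around that center.
\item It has $|X|\ge v_2$. Being balanced, it lies in $\{b\le L^C\gamma\}$. There $|X\cdot\nabla b|\le L^C\gamma$, so its angular velocity never vanishes and it goes around the disc. Every point between it and $\partial D$ is then within $L^C\gamma$ of it, and has $|X|\ge v_2/2$.
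\end{itemize}
The $L^{-C}$-regular orbit $O_{h_0}$ lies neither in such a small disc nor in such a thin collar. Hence the inner boundary of $U$ has the first form and the outer boundary has the second.

Thus $X$ has a single zero $z$, which is a center in $Z$, and $|X|\ge v_2/2$ outside its box. This gives (i). All nonconstant interior orbits are balanced, so Lemma \ref{deriv} and continuity give the bounds on $\|\phi^t\|_k$ in (ii). Finally, $|\phi^T-\id|\lesssim\gamma$ on $U$ by \eqref{isoch}. Every point of $D$ is within $L^C\gamma$ of $U$, and $\|\phi^T\|_1\lesssim L^C$. Hence $\|\phi^T-\id\|_0\le L^C\gamma$.
\end{proof}

\section{The twist theorem}

We use the KAM theorem in the following form, with $\mathbb T=\mathbb R/\mathbb Z$.

\begin{theorem}[Moser \cite{M}, Lazutkin \cite{L}, P\"oschel \cite{P}]\label{moser}
There exist $\ell\in\mathbb N$ and $c_0>0$ with the following property. Let $F:\mathbb T\times[-1,1]\to\mathbb T\times\mathbb R$ be a smooth exact area-preserving embedding that is $c_0$-close in $C^\ell$ to $(\theta,Y)\mapsto(\theta+\alpha\pm Y,Y)$ for some $\alpha\in\mathbb R$. Then at least half of the area of $\mathbb T\times[-1,1]$ is filled with disjoint invariant $C^1$ graphs, on each of which $F$ is conjugate to a Diophantine rotation.
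\end{theorem}

\begin{lemma}\label{twist}
There is an absolute constant $C$ with the following property. Let $r\ge\ell+10$, let $L$ be large, and let $\gamma\le1/L$. Suppose that an $L$-normalized vector field has a $\gamma$-regular orbit with $|T'|\ge\gamma$. If $\gamma\le\tau\le1$, $e\in\mathcal D$ and $\|e-\id\|_\ell\le\gamma^C$, then $g=\phi^\tau\circ e$ has KAM circles.
\end{lemma}

\begin{proof}
Call a quantity \textit{moderate} if it is at most $\gamma^{-C}$. Let the orbit be $O_{h_1}$. Near it, the field $W=\nabla H/|\nabla H|^2$ has moderate derivatives up to order $\ell+3$. For $|h-h_1|\le\gamma^C$, its flow therefore carries $O_{h_1}$ to $\gamma/2$-regular orbits $O_h$, whose periods are within a factor $2$ of $T(h_1)$. These orbits fill an area $\int T(h)\,dh\le\int_D\omega$. So the periods are moderate.

Let $c(h)\in O_h$ be an integral curve of $W$. By Lemma \ref{deriv} and the implicit function theorem, the function $T(h)$ and the embedding
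$$(\theta,h)\longmapsto\phi^{\theta T(h)}(c(h)),\qquad\theta\in\mathbb T,$$
have moderate derivatives up to order $\ell+2$. The embedding pulls $\omega$ back to $\pm T(h)\,d\theta\wedge dh$, so its inverse has moderate derivatives too. Put $y=\int_{h_1}^hT$. In the area-preserving chart $(\theta,y)$ the flow is
$$\phi^t(\theta,y)=(\theta+t\nu(y),y),\qquad\nu=1/T,\qquad|\nu'(0)|=|T'|/T^3\ge\gamma^C .$$

Now put $y=dY$ with $|Y|\le2$, and $m=\lceil(\tau d|\nu'(0)|)^{-1}\rceil$, where $d$ is a sufficiently high fixed power of $\gamma$. Then $m$ is moderate. By Taylor's formula, in the chart $(\theta,Y)$ the map $\phi^{m\tau}$ is $c_0/2$-close in $C^\ell$ to $(\theta+\alpha\pm Y,Y)$, with $\alpha=m\tau\nu(0)$. We have
\begin{equation}\label{expand}
g^m=\phi^{m\tau}\circ e_{m-1}\circ\dots\circ e_0,\qquad e_j=\phi^{-j\tau}\circ e\circ\phi^{j\tau}.
\end{equation}
In the chart, $\|e_j-\id\|_\ell$ is at most a moderate multiple of $\|e-\id\|_\ell$. If the latter is a high enough power of $\gamma$, then the composition is defined in the chart for $|Y|\le1$. By the estimate \eqref{prod}, $g^m$ is then $c_0$-close in $C^\ell$ to the linear twist.

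This map is exact, because each circle $\{Y=\mathrm{const}\}$ and its image bound discs in $D$ of the same $\omega$-area. Theorem \ref{moser} gives the invariant curves. They bound nested discs in $D$, which are $g^m$-invariant.
\end{proof}

\section{Perturbation of the identity map}

\begin{proposition}\label{step}
There exist integers $N\ge16$, $A\ge2$, $r\ge2$ and a number $\Lambda_0>1$ such that, for $\Lambda\ge\Lambda_0$, every $g\in\mathcal S(\Lambda)$ has one of the following properties.
\begin{enumerate}
\item[(1)] $g$ has KAM circles.
\item[(2)] $g\in\mathcal S(\Lambda^A)$.
\item[(3)] $g$ has at most one fixed point, none on $\partial D$, and $g^m\in\mathcal S(\Lambda^A)$ for some $m\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N$ and $A$ large compared with the absolute constants $C$ below. Then take $P$ large compared with $AN$, then $r\ge20P$, and finally $\Lambda_0$ large. Put
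$$L=\Lambda^9,\qquad Q=\Lambda^{2AN},\qquad\gamma=Q^{-4}.$$

Let $\delta=\|g-\id\|_0$. If $\delta\le\Lambda^{-AN}$, then (2) holds. Otherwise Lemma \ref{aver} gives $g=\phi^\tau\circ e$, where $X$ is $L$-normalized and $\gamma\le\tau\le2\Lambda^{-N}$. If some $\gamma$-regular orbit has $|T'|\ge\gamma$, then (1) holds by Lemma \ref{twist}, because $\|e-\id\|_\ell\lesssim\Lambda^{2\ell-P}$. So we may assume that Proposition \ref{notwist} applies, and we prove (3).

We have
$$\|\tau^{-1}(g-\id)-X\|_1\lesssim L^C\tau+\Lambda^{2-P}\lesssim L^C\Lambda^{-N}.$$
By Proposition \ref{notwist}(i), all zeros of $g-\id$ lie within $L^C\Lambda^{-N}$ of $z$. For large $N$ this ball is in the interior of $D$, and $g-\id$ is injective on it. This proves the assertion about fixed points.

By Proposition \ref{notwist}(ii) and \eqref{interp}, $\|\phi^{\pm T}-\id\|_1\lesssim L^C\gamma^{1/2}=L^CQ^{-2}$. Hence \eqref{prod} applies to any product of at most $Q+1$ copies of $\phi^{\pm T}$. Together with \eqref{comp} this gives
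\begin{equation}\label{long}
\|\phi^t\|_1\lesssim L^C,\qquad\|\phi^t\|_r\lesssim QL^{Cr}\qquad\text{for }|t|\le(Q+1)T .
\end{equation}
The point is that $Q$ enters only to the first power.

By Dirichlet's theorem there are integers $1\le m\le Q$ and $l\ge0$ with $|m\tau-lT|\le T/Q$. Since $\tau\le T/2$, we have $l\le Q$. Therefore
$$\|\phi^{m\tau}-\id\|_0\le T/Q+QL^C\gamma .$$
Write $g^m$ as in \eqref{expand}. By Lemma \ref{aver}, \eqref{long} and \eqref{comp},
$$\|e_j-\id\|_0\lesssim L^C\Lambda^{-P},\qquad\|e_j-\id\|_r\lesssim QL^{Cr}.$$
Interpolation gives $\|e_j-\id\|_1\le\Lambda^{-P/2}\le1/Q$. So we may apply \eqref{prod} again, and then \eqref{comp}. We obtain
$$\|g^m-\id\|_0\lesssim L^C\big(Q^{-1}+Q\gamma+Q\Lambda^{-P}\big),\qquad\|g^m-\id\|_r\lesssim Q^2L^{Cr}.$$
The first quantity is at most $\Lambda^{-AN}$. For the second, $L^{Cr}\le\Lambda^{Ar/2}$ because $A$ is large compared with $C$, and $Q^2\le\Lambda^{Ar/4}$ because $r\ge16N$. Thus $g^m\in\mathcal S(\Lambda^A)$.
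\end{proof}

\begin{theorem}\label{model}
There exist $r$ and $\epsilon>0$ such that every $f\in\mathcal D$ with $\|f-\id\|_r<\epsilon$ has at least one of the following properties.
\begin{enumerate}
\item[(a)] $f$ has KAM circles.
\item[(b)] $f$ has finite order.
\item[(c)] $f$ has exactly one periodic point, which is interior. It has zero topological entropy, and $f^{q_n}\to\id$ in $C^1$ for some $q_n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\epsilon=\Lambda_0^{-N}$, so that $f\in\mathcal S(\Lambda_0)$. Suppose that neither (a) nor (b) holds. Then no iterate of $f$ has KAM circles. Proposition \ref{step} gives integers $1=q_0\le q_1\le\cdots$ with
$$f^{q_n}\in\mathcal S(\Lambda_n),\qquad\Lambda_n=\Lambda_0^{A^n}.$$
By \eqref{interp}, $f^{q_n}\to\id$ in $C^1$. Since $f$ has infinite order, $q_n\to\infty$. Hence case (3) occurs for infinitely many $n$.

If $F$ is a finite invariant set, then $f^{q_n}$ fixes $F$ pointwise for all large $n$. By (3), $F$ has at most one point, and this point is interior. A fixed point exists by Brouwer's theorem. Finally,
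$$h_{\mathrm{top}}(f)=\frac{h_{\mathrm{top}}(f^{q_n})}{q_n}\le\frac{2\log\max\|Df^{q_n}\|}{q_n}\longrightarrow0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{maps}]
Every rotation has an iterate of bounded order within any prescribed distance of the identity. Each of the three conclusions passes from an iterate of $f$ to $f$. So we may assume that $f$ is close to the identity. On the sphere $f$ then has a fixed point, which we place at the south pole.

Define $p:D\to\Sigma$ as follows. For the disc, let $p(x)=x\sqrt{2-|x|^2}$, so that $1-|p|^2=b^2$. For the sphere, let $p(x)$ have longitude $\arg x$ and colatitude $\psi$, where $\cos(\psi/2)=b(x)$. In both cases $p$ is a smooth embedding on the interior of $D$, and it pulls the area form back to a constant multiple of $\omega$.

The map $f$ lifts to an element of $\mathcal D$ close to the identity, with the loss of one derivative. On the disc, $f$ multiplies $b^2$ by a smooth function $k$ close to $1$, so the lift multiplies $b$ by $\sqrt k$. On the sphere, $be^{i\theta}$ is a smooth coordinate at the south pole. In this coordinate
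$$f(be^{i\theta})=b\int_0^1Df(sbe^{i\theta})\,e^{i\theta}\,ds,$$
and the integral is close to $e^{i\theta}$. Now apply Theorem \ref{model} to the lift and project by $p$.

For the last assertion, in case (a) the map is not ergodic. In cases (b) and (c) it has zero entropy and a sequence of iterates converging to the identity, so it is not mixing.
\end{proof}

\section{Perturbation of the round metric}

It remains to pass from the geodesic flow to a map in $\mathcal D$. We need Seifert's theorem \cite{S} (see also \cite{W}): a vector field on $S^3\subset\mathbb C^2$ that is sufficiently $C^1$ close to the Hopf field $(iz_1,iz_2)$ has a closed orbit whose period is close to $2\pi$.

\begin{proof}[Proof of Main Theorem]
Below, ``close'' means close in a finite norm. Each step loses a bounded number of derivatives, and we enlarge $r$ accordingly.

Identify the unit tangent bundle of the Finsler metric with that of the round metric by radial projection, and pass to the double cover $S^3$. After a constant change of time, the geodesic flow lifts to the flow of a vector field $Y$ close to the Hopf field. It preserves a volume form $\Omega$ close to the standard one.

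Seifert's closed orbit solves a differential equation close to that of the Hopf flow, so it is close to a Hopf fiber. After applying a diffeomorphism close to a unitary map, we may assume that it is the circle $\{z_2=0\}$. Regard $D$ as a subset of $\mathbb C$, and consider
$$D\times(\mathbb R/2\pi\mathbb Z)\to S^3,\qquad(x,t)\longmapsto\Big(e^{it}x\sqrt{2-|x|^2},\ e^{it}b(x)\Big).$$
This is the polar blow-up of that circle. It lifts the Hopf field to $\partial_t$, and the standard volume to a multiple of $\omega\wedge dt$. The second component $Y_2$ of $Y$ vanishes on $\{z_2=0\}$. Hence $\dot b/b+i\dot t=Y_2/z_2$ is smooth up to the boundary and close to $i$. So $Y$ lifts to a smooth vector field that is close to $\partial_t$ and tangent to the boundary.

Its first return map $f$ to $D\times\{0\}$ is therefore a diffeomorphism of $D$ close to the identity. It preserves the restriction of $\iota_Y\Omega$. After multiplication by a constant, this form is $\rho\,\omega$, where $\rho$ is close to $1$ and $\int\rho\,\omega=\int\omega$. Near $\partial D$, in the coordinates $(\theta,b)$, the map
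$$(\theta,b)\longmapsto\Big(\theta,\ b\,\Big(2\int_0^1\rho(\theta,sb)\,s\,ds\Big)^{1/2}\Big)$$
pulls $\omega$ back to $\rho\,\omega$. Cut it off to a diffeomorphism of $D$, and then apply Moser's deformation argument in the interior. This conjugates $f$, by a map close to the identity, to an element of $\mathcal D$ close to the identity. So Theorem \ref{model} applies to $f$.

Suppose that $f$ has KAM circles. Each circle is a minimal set of $f^m$, so any two of its images under iterates of $f$ are equal or disjoint. It therefore sweeps out an embedded invariant torus in $S^3$, on which the flow is minimal. The deck involution maps this torus to itself or to a disjoint one. Its projection to the unit tangent bundle is thus a closed surface with a minimal flow, that is, a torus. These tori fill a set of positive Liouville measure. The thin invariant annuli from Section 2 sweep out nonempty invariant open sets whose closures have arbitrarily small measure. This gives (a).

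If $f$ has finite order, then all orbits are closed, which is (b). In the remaining case the flow on $S^3$ has exactly two closed orbits, namely $\{z_2=0\}$ and the orbit of the fixed point of $f$. The geodesic flow is a factor of a suspension of $f$, so its topological entropy is zero. This gives (c).

Finally, a reversible Finsler metric on $S^2$ has infinitely many closed geodesics. This is due to Bangert \cite{Ba} and Franks \cite{Fr} in the Riemannian case, and is proved in general in \cite{DMMS}. So (c) is impossible for reversible metrics.
\end{proof}

\begin{remark}
The proof only uses that the flow lifts to a volume-preserving perturbation of the Hopf flow. The same three alternatives therefore hold for weak magnetic fields on $S^2$, and on the energy levels of small perturbations of the isotropic harmonic oscillator with two degrees of freedom.
\end{remark}

\begin{remark}
Suppose that $f\in\mathcal D$ is $C^r$ close to the identity, has at least two fixed points, and has $\delta=\|f-\id\|_0>0$. Apply Proposition \ref{step} with $\Lambda=\delta^{-1/N}$. Only case (1) is possible, and the circles found in Lemma \ref{twist} fill an area of at least a fixed power of $\delta$. No lower bound independent of $f$ can hold, since $f$ may be supported in a very small disc.
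\end{remark}

\begin{remark}
Our value of $r$ is large, and we have not tried to optimize it. The argument uses the integrability of autonomous Hamiltonian flows on surfaces. It gives no information about $S^n$ for $n\ge3$, or about positively curved metrics on $S^2$ that are not $C^r$ close to the round one.
\end{remark}

\end{document}
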